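\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,array}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ff}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\mr}{\mathsf{minrk}}
\newcommand{\rk}{\mathsf{rank}}
\newcommand{\cc}{\mathsf{cc}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\spn}{\mathsf{span}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\be}{\boldsymbol{e}}
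\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\btau}{\boldsymbol{\tau}}
\newcommand{\bM}{\boldsymbol{M}}
\newcommand{\bN}{\boldsymbol{N}}
\newcommand{\bP}{\boldsymbol{P}}
\newcommand{\bC}{\boldsymbol{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal Linear Index Codes Are Hard to Approximate within $n^{1/2-\eps}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The length of a shortest scalar linear index code equals the \emph{min-rank} of the side information digraph. Dau, Skachek, and Chee proved that recognizing digraphs of min-rank two over the binary field is NP-complete. Later work ruled out every constant approximation factor over each fixed finite field. In this work, a polynomial factor is ruled out over all fields at once. For every $\eps>0$, it is shown to be NP-hard under randomized reductions to distinguish graphs of order $n$ that can be covered by $n^{\eps}$ cliques from those whose min-rank is at least $n^{1/2-\eps}$ over every field. The same gap follows for the orthogonality dimension and for exact low-rank matrix completion.

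The main ingredient is an exponential lower bound on the min-ranks associated with the powers of a graph built from a $2$-to-$1$ game.
\end{abstract}

\section{Introduction}

In Index Coding with Side Information (ICSI)~\cite{BirkKol}, a sender broadcasts to $n$ receivers, each of which requests one message and already holds some of the others. Coding across the messages can make the broadcast much shorter than $n$. Bar-Yossef \emph{et al.}~\cite{BBJK} identified the length of a shortest scalar linear code with the min-rank of the side information digraph, a parameter that Haemers~\cite{Haemers} had introduced to bound the Shannon capacity. Designing a good linear code therefore amounts to computing, or at least approximating, a min-rank.

Peeters~\cite{Peeters} showed that it is NP-hard, over any field, to decide whether a graph has min-rank at most three. Dau, Skachek, and Chee~\cite{DSC} showed that for digraphs over $\ff_2$ the hardness begins at min-rank two, which excludes approximation factors below $3/2$. Langberg and Sprintson~\cite{LS} excluded all constant factors over a fixed finite field under a variant of the Unique Games Conjecture. Chawin and Haviv~\cite{CH} did so assuming only $\mathrm{P}\neq\mathrm{NP}$. The recent theorem of Fei, Minzer, and Wang~\cite{FMW} on coloring $3$-colorable graphs, combined with the argument of~\cite{LS}, makes it NP-hard to distinguish min-rank three from any larger constant over a fixed finite field.

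All of these gaps are constant, and a recent account of the problem~\cite{PW} lists constant factors as the strongest known inapproximability. The best known algorithm for graphs has ratio $O(n/\log^2 n)$ (see~\cite{CH2,PW}). For the chromatic number, the corresponding gap was closed by hardness within $n^{1-\eps}$~\cite{FK,Zuckerman}, and Chawin and Haviv~\cite{CH} asked whether such a result holds for the min-rank and the orthogonality dimension. The coloring theorem does not transfer directly, since the min-rank of a graph can be exponentially smaller than the chromatic number of its complement.

In this paper, we prove that unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the min-rank of a graph of order $n$ cannot be approximated within $n^{1/2-\eps}$ in polynomial time (Theorem~\ref{thm:main} and Corollary~\ref{cor:approx}). The table below compares the known gaps. The row marked ``$*$'' is proved here.

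\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|l|}
\hline
Min-ranks that are hard to distinguish & Input & Field & Reduction & Source\\
\hline
$\le 3$ and $\ge 4$ & graph & any fixed & deterministic & \cite{Peeters}\\
\hline
$\le 2$ and $\ge 3$ & digraph & $\ff_2$ & deterministic & \cite{DSC}\\
\hline
$\le k$ and $\ge 2^{(1-o(1))k/2}$, $k$ a large constant & graph & fixed finite & deterministic & \cite{CH}\\
\hline
$\le 3$ and $\ge k$, $k$ a constant & graph & fixed finite & deterministic & \cite{FMW,LS}\\
\hline
$\le n^{\eps}$ and $\ge n^{1/2-\eps}$ & graph & all at once & randomized & $*$\\
\hline
\end{tabular}
\end{center}

On the YES side, the short code is of the simplest kind: the sender transmits one sum for each clique in a clique cover. On the NO side, no choice of field gives a short scalar linear code, even if the field depends on the instance. The result answers the question of~\cite{CH} only in part, since we obtain the exponent $1/2$ rather than $1$ and our reduction is randomized.

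The proof has two stages. First, from a $2$-to-$1$ game of small value we build a graph whose $t$th power requires dimension more than $2^{at}$, where $a$ is an arbitrarily large constant. The bound persists on every set containing half of the vertices. Second, we show that a bound of $R$ on the dimension survives when only slightly more than $R^2$ random vertices of the power are kept. The second stage is the source of the exponent $1/2$.

Several ideas are borrowed. Sampling from a graph power is due to Berman and Schnitger~\cite{BS} and was applied to coloring by Feige and Kilian~\cite{FK}. Our graph is a biased long code construction in the style of~\cite{DinurSafra,KR,DMR}. Replacing a class of vertices by the span of its vectors appears in~\cite{CH}. Other debts are noted where they occur. The new part is the decoding in Theorem~\ref{thm:power}, which extracts a strategy for the repeated game from a matrix of rank $R$ over an arbitrary field while losing only a fixed power of $R$.

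Section~\ref{sec:notation} fixes the notation, and Section~\ref{sec:icsi} recalls the ICSI problem. Section~\ref{sec:lemmas} contains three general lemmas. The lower bound for graph powers is proved in Section~\ref{sec:power} and the sampling bound in Section~\ref{sec:sampling}. They are combined in Section~\ref{sec:hardness}. Open problems are listed in Section~\ref{sec:conclusion}.

\section{Notation and Definitions}
\label{sec:notation}

We write $[n]=\{1,\ldots,n\}$, and logarithms are to base two. For vectors $\bx,\by\in\ff^R$ over a field $\ff$, let $\ip{\bx}{\by}=\sum_i x_iy_i$. A \emph{$\sigma$-random subset} of a finite set contains each element independently with probability $\sigma$. We call $\sigma/(1-\sigma)$ its \emph{odds}.

Graphs are finite and simple. The vertex set of a graph $\G$ is $\V(\G)$, its \emph{order} is $|\V(\G)|$, and its complement is $\overline{\G}$. The \emph{clique cover number} $\cc(\G)$ is the least number of cliques that partition $\V(\G)$, that is, the chromatic number of $\overline{\G}$.

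The \emph{$t$th power} $\HH^t$ of a graph $\HH$ has vertex set $\V(\HH)^t$. Two tuples $\bh$ and $\bh'$ are adjacent in $\HH^t$ if $h_j$ and $h'_j$ are adjacent in $\HH$ for at least one $j\in[t]$. If $\mu$ is a probability distribution on $\V(\HH)$, then $\mu^t$ denotes the product distribution on $\V(\HH)^t$.

\begin{definition}
A \emph{$2$-to-$1$ game} $\Psi$ consists of a bipartite multigraph with left side $U$, right side $V$, and edge set $E$, a probability distribution on $E$, and a map $\pi_e:[2L]\to[L]$ for each $e\in E$, under which every element of $[L]$ has exactly two preimages. A \emph{labeling} is a pair of maps $f:U\to[2L]$ and $g:V\to[L]$. It \emph{satisfies} an edge $e$ with endpoints $u\in U$ and $v\in V$ if $\pi_e(f(u))=g(v)$. The \emph{value} $\val(\Psi)$ is the largest probability with which a labeling satisfies a random edge.
\end{definition}

In the repeated game $\Psi^{\otimes k}$, we draw $k$ independent edges. One player, Alice, sees their left endpoints, and the other, Bob, sees their right endpoints. Each player returns $k$ labels, and they win if all $k$ edges are satisfied. The largest winning probability is $\val(\Psi^{\otimes k})$. Private or shared randomness that is independent of the edges does not increase it.

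We use the following three known results. The first is the $2$-to-$1$ Games Theorem with imperfect completeness.

\begin{theorem}[\cite{KMS1,DKKMS,DKKMS2,BKS,KMS}]
\label{thm:2to1}
For every $\eta>0$ there is an $L_0$ such that the following problem is NP-hard. Given a $2$-to-$1$ game $\Psi$ with $L\le L_0$ and the uniform distribution on its edges, distinguish $\val(\Psi)\ge1-\eta$ from $\val(\Psi)\le\eta$.
\end{theorem}

\begin{theorem}[Dinur and Steurer~\cite{DinurSteurer}]
\label{thm:rep}
If a $2$-to-$1$ game $\Psi$ has value at most $\delta$, then $\val(\Psi^{\otimes k})\le(4\delta)^{k/4}$ for every $k\ge1$.
\end{theorem}

\begin{theorem}[Hypercontractivity, see {\cite[Ch.~9]{ODonnell}}]
\label{thm:hyper}
Let $\omega$ be a uniformly random bit string. Obtain $\omega^*$ by keeping each bit independently with probability $\rho$ and replacing it by an erasure symbol otherwise. Then every function $\phi$ with values in $[0,1]$ satisfies
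\[
\EE\Big[\big(\EE[\phi(\omega)\mid\omega^*]\big)^2\Big]\le\big(\EE[\phi(\omega)]\big)^{2/(1+\rho)}.
\]
\end{theorem}

In the notation of~\cite{ODonnell}, the left side is $\|T_{\sqrt\rho}\,\phi\|_2^2$. The theorem is thus the inequality $\|T_{\sqrt\rho}\,\phi\|_2\le\|\phi\|_{1+\rho}$, combined with $\phi^{1+\rho}\le\phi$.

\section{Index Coding and Min-Rank}
\label{sec:icsi}

An ICSI instance with $n$ receivers is described by a digraph on $[n]$. Receiver $i$ requests the $i$th message and knows the $j$th message whenever $(i,j)$ is an arc. In a \emph{scalar linear index code} of length $k$ over $\ff$, the messages are elements of $\ff$, and the sender broadcasts $k$ linear combinations of them from which every receiver can decode. A graph is regarded as a symmetric digraph. We only construct graphs, so our hardness results hold for digraphs as well.

\begin{definition}[\cite{Haemers}]
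A matrix $\bM\in\ff^{n\times n}$ \emph{fits} a graph $\G$ on $[n]$ if its diagonal entries are nonzero and $M_{i,j}=0$ for all distinct nonadjacent $i$ and $j$. The \emph{min-rank} $\mr_\ff(\G)$ is the least rank of such a matrix.
\end{definition}

\begin{theorem}[\cite{Haemers,BBJK,LubetzkyStav}]
\label{thm:known}
A shortest scalar linear index code for $\G$ over $\ff$ has length $\mr_\ff(\G)$. Moreover, $\mr_\ff(\G)\le\cc(\G)$.
\end{theorem}

It is convenient to work with the complement of the side information graph, whose edges mark the entries that must vanish.

\begin{definition}
Let $\HH$ be a graph and $S\subseteq\V(\HH)$. A \emph{representation} of $S$ of dimension $R$ over $\ff$ consists of vectors $\bx_h,\by_h\in\ff^R$, $h\in S$, such that $\ip{\bx_h}{\by_h}\ne0$ for all $h\in S$, and $\ip{\bx_h}{\by_{h'}}=0$ whenever $h,h'\in S$ are adjacent in $\HH$.
\end{definition}

By factoring a fitting matrix, we see that $\mr_\ff(\overline{\HH})\le R$ if and only if $\V(\HH)$ has a representation of dimension $R$ over $\ff$.

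\section{Three Lemmas}
\label{sec:lemmas}

\subsection{Spanning by Almost Disjoint Sets}

The first lemma says that if subspaces of $\ff^R$ are indexed by sets, then the subspace of a random set lies in the span of the subspaces of sets that barely meet it. The size of the ground set does not enter the bound. The proof takes an entrywise product with an intersection matrix of Frankl--Wilson type~\cite{FW}, a device applied to min-ranks in~\cite{LubetzkyStav,Haviv}.

\begin{lemma}
\label{lem:span}
Let $Y$ be a finite set, let $X_P$ be a subspace of $\ff^R$ for each $P\subseteq Y$, and let $s\ge1$ be an integer. Call $P$ \emph{isolated} if
\[
X_P\not\subseteq\sum_{P'\subseteq Y,\ |P'\cap P|<s}X_{P'}.
\]
For $0<\sigma<1$, a $\sigma$-random subset of $Y$ is isolated with probability at most $R\,(\sigma/(1-\sigma))^s$.
\end{lemma}

\begin{proof}
Let $N=|Y|$, and let $\mathcal{F}_k$ be the family of isolated sets of size $k$. If $k<s$, then $\mathcal{F}_k$ is empty, as $X_P$ occurs in the sum. Suppose that $k\ge s$. For each $P\in\mathcal{F}_k$, choose $\bx_P\in X_P$ outside the displayed sum, and choose $\by_P$ orthogonal to that sum with $\ip{\bx_P}{\by_P}=1$. The matrix $\bM=(\ip{\bx_{P'}}{\by_P})_{P',P\in\mathcal{F}_k}$ has rank at most $R$, has ones on its diagonal, and vanishes where $|P'\cap P|<s$.

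Consider the polynomial
\[
\psi(z)=\binom{z-s}{k-s}=\frac{1}{(k-s)!}\prod_{i=s}^{k-1}(z-i).
\]
It takes integer values at integers, vanishes at $s,\ldots,k-1$, and satisfies $\psi(k)=1$. Let $\bN=(\psi(|P'\cap P|))_{P',P\in\mathcal{F}_k}$. As a function of $P$, each row of $\bN$ is a rational linear combination of the indicators $\mathbf{1}[I\subseteq P]$ with $|I|\le k-s$. On sets $P$ of size $k$ we have
\[
\binom{k-|I|}{k-s-|I|}\mathbf{1}[I\subseteq P]=\sum_{I'\supseteq I,\ |I'|=k-s}\mathbf{1}[I'\subseteq P].
\]
Hence $\bN$ has rank at most $\binom{N}{k-s}$ over the rationals. Since its entries are integers, the same bound holds over $\ff$.

The entrywise product of $\bM$ and $\bN$ is the identity matrix, and it is a submatrix of their Kronecker product. Therefore $|\mathcal{F}_k|\le R\binom{N}{k-s}$. The probability in question is at most
\[
R\sum_{k=s}^N\binom{N}{k-s}\sigma^k(1-\sigma)^{N-k}
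=R\Big(\frac{\sigma}{1-\sigma}\Big)^s\sum_{i=0}^{N-s}\binom Ni\sigma^i(1-\sigma)^{N-i}
\le R\Big(\frac{\sigma}{1-\sigma}\Big)^s.\qedhere
\]
\end{proof}

\subsection{Two Independent Copies}

\begin{lemma}
\label{lem:copies}
Let $(\bx,\by,Z)$ be a random triple with finitely many values, where $\bx,\by\in\ff^R$ and $\Pr[\ip{\bx}{\by}\ne0]\ge\theta$. Given $Z$, let $(\tilde\bx,\tilde\by)$ be an independent copy of $(\bx,\by)$. Then $\Pr[\ip{\tilde\bx}{\by}\ne0]\ge\theta^2/R^2$.
\end{lemma}

\begin{proof}
Fix a value $z$ for which $\theta_z=\Pr[\ip{\bx}{\by}\ne0\mid Z=z]$ is positive. Draw $R+1$ independent pairs $(\bx_i,\by_i)$, each conditioned on $Z=z$ and $\ip{\bx}{\by}\ne0$. The matrix $(\ip{\bx_i}{\by_j})$ is singular and has a nonzero diagonal, so some entry above the diagonal is nonzero. These $\binom{R+1}{2}\le R^2$ entries are identically distributed, so each is nonzero with probability at least $1/R^2$. Thus $\Pr[\ip{\tilde\bx}{\by}\ne0\mid Z=z]\ge\theta_z^2/R^2$. The claim follows from $\EE[\theta_Z^2]\ge\theta^2$.
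\end{proof}

\subsection{Removing Correlated Randomness}

The next lemma shows that two parties who agree using noisy copies of a random string also agree without it, at a polynomial cost. The argument follows that of Bogdanov and Mossel~\cite{BM} on extracting common random bits.

\begin{lemma}
\label{lem:decouple}
Let $\omega$ and $\omega^*$ be as in Theorem~\ref{thm:hyper}, with $\rho=63/64$. Let $F$ be computed from $\omega$ and let $G$ be computed from $\omega^*$, each with its own independent private randomness and with values in a finite set. Then
\[
\sum_b\Pr[F=b]\Pr[G=b]\ge\Pr[F=G]^{254}.
\]
\end{lemma}

\begin{proof}
Put $\phi_b=\Pr[F=b\mid\omega]$ and $\gamma_b=\Pr[G=b\mid\omega^*]$, with means $p_b$ and $q_b$. Let $\lambda=1/254$, so that $1/(1+\rho)=1/2+\lambda$. By the Cauchy--Schwarz inequality, Theorem~\ref{thm:hyper}, and $\EE[\gamma_b^2]\le q_b$,
\[
\Pr[F=G]=\sum_b\EE\big[\EE[\phi_b\mid\omega^*]\,\gamma_b\big]
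\le\sum_b p_b^{1/2+\lambda}q_b^{1/2}
=\sum_b(p_bq_b)^{\lambda}\,p_b^{1/2}\,q_b^{1/2-\lambda}.
\]
Since $\sum_bp_b=\sum_bq_b=1$, H\"older's inequality bounds the last sum by $(\sum_bp_bq_b)^\lambda$.
\end{proof}

\section{Graphs Whose Powers Require Large Dimension}
\label{sec:power}

From now on, $a\ge2$ is an integer and
\begin{equation}
\label{eq:parameters}
K=3200a^2,\qquad Q=2^{24a},\qquad D=2^{90000a}.
\end{equation}
These constants are not optimized. Let $\Psi$ be a $2$-to-$1$ game with the uniform distribution on its edges.

\subsection{The Construction}

A \emph{star} is a sequence $c$ of $D$ edges of $\Psi$, not necessarily distinct, with a common left endpoint. We call this endpoint the \emph{center} of $c$. To draw a \emph{random star}, take the left endpoint of a random edge, and then choose $D$ edges at that vertex independently and uniformly. Each edge of a random star is uniformly distributed in $E$.

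As in~\cite{KR}, we pass to a game $\Psi_D$ whose left vertices are the stars and whose right side is $V$. A random edge of $\Psi_D$ is obtained by drawing a random star $c$ and a uniformly random one of its $D$ edges, say $e$. It joins $c$ to the right endpoint of $e$ and carries the map $\pi_e$.

\begin{lemma}
\label{lem:star}
$\val(\Psi_D)^2\le1/D+2\,\val(\Psi)$.
\end{lemma}

\begin{proof}
Fix an optimal labeling of $\Psi_D$, with right part $g$. For an edge $e\in E$ with right endpoint $v$, let $I_e=\pi_e^{-1}(g(v))$, a set of size two. Let $p$ be the probability that $I_e\cap I_{e'}\ne\varnothing$, where $e$ and $e'$ are the first two edges of a random star. Label each $u\in U$ by choosing a random edge $e$ at $u$ and a random element of $I_e$. Together with $g$, this satisfies a random edge of $\Psi$ with probability at least $p/2$. Hence $p\le2\,\val(\Psi)$.

Let $\xi$ be the fraction of satisfied edges of $\Psi_D$ at a random star. If two edges $e$ and $e'$ of a star are both satisfied, then the label of the star lies in $I_e\cap I_{e'}$. Therefore $\val(\Psi_D)^2=\EE[\xi]^2\le\EE[\xi^2]\le1/D+p$.
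\end{proof}

We extend each $\pi_e$ to a map $[2L]\times[K]\to[L]\times[K]$ that leaves the second coordinate unchanged.

\begin{definition}
The graph $\HH_\Psi$ has as vertices all triples $(c,\tau,A)$, where $c$ is a star, $\tau\in[Q]$ is a \emph{tag}, and $A\subseteq[2L]\times[K]$. Two vertices $(c,\tau,A)$ and $(c',\tau',A')$ are adjacent if both of the following conditions hold:
\begin{enumerate}
\item[(C1)] $\tau\ne\tau'$;
\item[(C2)] there are edges $e$ of $c$ and $e'$ of $c'$ with the same right endpoint such that $\pi_e(A)\cap\pi_{e'}(A')=\varnothing$.
\end{enumerate}
The distribution $\mu$ on $\V(\HH_\Psi)$ chooses a random star, a uniform tag, and a $(1/32)$-random set $A$, independently.
\end{definition}

The tags serve to color the few vertices on which an almost satisfying labeling fails.

\subsection{Games of Large Value}

\begin{lemma}
\label{lem:yes}
If $\val(\Psi)\ge1-\eta$, then $\HH_\Psi$ has a proper coloring with $K$ \emph{ordinary} colors and $Q$ \emph{exceptional} colors, in which the vertices of exceptional color have total measure at most $D\eta+(31/32)^K$.
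\end{lemma}

\begin{proof}
Let $(f,g)$ be an optimal labeling. Call a vertex $(c,\tau,A)$ \emph{good} if all edges of $c$ are satisfied and $(f(u),\kappa)\in A$ for some $\kappa\in[K]$, where $u$ is the center of $c$. Give it the least such $\kappa$ as its ordinary color. Give every other vertex its tag as its exceptional color. The bound on the measure is a union bound.

Vertices with the same exceptional color violate (C1). Suppose that $(c,\tau,A)$ and $(c',\tau',A')$ have the same ordinary color $\kappa$. If edges $e$ of $c$ and $e'$ of $c'$ share the right endpoint $v$, then $(g(v),\kappa)\in\pi_e(A)\cap\pi_{e'}(A')$. Hence these two vertices violate (C2).
\end{proof}

\subsection{Games of Small Value}

\begin{theorem}
\label{thm:power}
Suppose that $\val(\Psi)\le1/D$, and let $t\ge1$. Then no set $S\subseteq\V(\HH_\Psi^t)$ with $\mu^t(S)\ge1/2$ has a representation of dimension $2^{at}$ over any field.
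\end{theorem}

\begin{proof}
Put $\ell=at$ and $R=2^\ell$. Note that $R\ge4$ and $R\ge2^t$. Suppose for contradiction that such a set $S$ has a representation $(\bx_{\bh},\by_{\bh})$ in $\ff^R$. Set $\bx_{\bh}=\by_{\bh}=\boldsymbol{0}$ for $\bh\notin S$. Then $\ip{\bx_{\bh}}{\by_{\bh'}}=0$ for all adjacent tuples $\bh$ and $\bh'$.

The plan is to move from a nonzero diagonal entry to a nonzero entry whose row set and column set overlap in only $O(\ell)$ places, and to use those places as answers in the repeated game. All choices below that are not random are made by a fixed rule.

\medskip
\noindent{\bf Step 1: A random experiment.}
Draw $t$ independent random edges of $\Psi_D$. The $j$th one consists of a star $c_j$ and an edge $e_j$ of $c_j$, with right endpoint $v_j$. Write $\bc$, $\be$, and $\bv$ for the resulting tuples, and draw $\btau\in[Q]^t$ uniformly. Let
\[
\Omega=[t]\times[2L]\times[K],\qquad\Omega'=[t]\times[L]\times[K].
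\]
The elements with first coordinate $j$ form the $j$th \emph{block}. Let $\pi:\Omega\to\Omega'$ act as $\pi_{e_j}$ on the $j$th block. Every element of $\Omega'$ has exactly two preimages.

A set $A\subseteq\Omega$ with blocks $A_1,\ldots,A_t$ determines the vertex $\bh(A)=((c_j,\tau_j,A_j))_{j\in[t]}$. We write $\bx(A)$ and $\by(A)$ for its vectors. They depend on $\bc$ and $\btau$, but not on $\be$.

Attach eight independent uniform bits to each element of $\Omega$, and let $\omega$ be the string of all these bits. Let $A$ be the set of elements whose first five bits are ones, and let $W$ be the set of elements whose last three bits are ones. Thus $A$ is $(1/32)$-random, $W$ is $(1/8)$-random, and they are independent. In particular, $\bh(A)$ has distribution $\mu^t$. Obtain $\omega^*$ by erasing each bit independently with probability $1/64$. Define
\begin{align*}
Z_2&=\pi(W)\cup\{b\in\Omega':\text{one of the $16$ bits attached to $\pi^{-1}(b)$ is erased}\},\\
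Z_1&=\Omega'\setminus(\pi(A)\cup Z_2),
\end{align*}
and let $Z=(Z_1,Z_2)$. The following two properties are immediate.
\begin{enumerate}
\item[(P1)] Given $(\bc,\be,\btau)$, the set $\pi(A)$ is $q$-random, and $Z_2$ is $r$-random and independent of $A$, where
\[
q=1-(31/32)^2\le1/16,\qquad r=1-(7/8)^2(63/64)^{16}\le1/2.
\]
In particular, $Z$ is independent of $(\bc,\be,\btau)$.
\item[(P2)] For fixed $\be$, the pair $Z$ is a function of $\omega^*$.
\end{enumerate}

\medskip
\noindent{\bf Step 2: Replacing the row.}
Let $Y=Z_1\cup\pi(A)$, and condition on $(\bc,\be,\btau,Y)$. By (P1), $\pi(A)$ is then a random subset of $Y$ with odds
\[
\frac{q}{(1-q)(1-r)}\le\frac12.
\]
Apply Lemma~\ref{lem:span} with $s=2\ell$ to the subspaces $X_P=\spn\{\bx(A'):\pi(A')=P\}$, $P\subseteq Y$. The set $\pi(A)$ is isolated with probability at most $R\,2^{-2\ell}\le1/4$.

Consequently, with overall probability at least $1/4\ge R^{-1}$, we have that $\bh(A)\in S$ and $\pi(A)$ is not isolated. In that case $\ip{\bx(A)}{\by(A)}\ne0$. Expanding $\bx(A)\in X_{\pi(A)}$, we find a set $A'\subseteq\Omega$ such that
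\[
\ip{\bx(A')}{\by(A)}\ne0,\qquad\pi(A')\subseteq Y,\qquad|\pi(A')\cap\pi(A)|<2\ell.
\]
Choose $A'$ as a function of $(\bc,\be,\btau,A,Y)$, and put $T=\pi(A')\cap\pi(A)$.

Now condition on $(\bc,\be,\btau,A,Y)$. The complement of $Y$ is $Z_2\setminus\pi(A)$, so $Z_2\cap\pi(A)$ is still an $r$-random subset of $\pi(A)$. Hence $T\cap Z_2=\varnothing$ with conditional probability at least $2^{-2\ell}=R^{-2}$. Altogether, with probability at least $R^{-3}$, the set $A'$ exists and
\begin{equation}
\label{eq:row}
\pi(A')\subseteq Z_1\cup T,\qquad T\cap Z_2=\varnothing,\qquad|T|<2\ell.
\end{equation}

\medskip
\noindent{\bf Step 3: Replacing the column.}
Among the sets $B\subseteq A\cup W$ with $|B\cap A|<5\ell$, choose a family $\B$ whose vectors $\by(B)$ form a basis of the span of all such vectors. Then $|\B|\le R$. We choose $\B$ as a function of $(\bc,\btau,A,W)$ alone. It is essential that $\be$ is not needed for this.

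Given $(\bc,\btau,A\cup W)$, the set $A$ is a random subset of $A\cup W$ with odds $8/31\le1/2$. Apply Lemma~\ref{lem:span} with $s=5\ell$ to the subspaces $\spn\{\by(B)\}$, $B\subseteq A\cup W$. It shows that $\by(A)\in\spn\{\by(B):B\in\B\}$, except with probability at most $R\,2^{-5\ell}=R^{-4}$.

Call the experiment \emph{successful} if this inclusion holds, the set $A'$ exists, and \eqref{eq:row} holds. Success has probability at least $R^{-3}-R^{-4}\ge R^{-4}$. In a successful experiment, we can choose $B\in\B$ with $\ip{\bx(A')}{\by(B)}\ne0$. By the definitions of $Z_1$ and $Z_2$,
\begin{equation}
\label{eq:column}
\pi(B)\subseteq Z_2\cup\pi(B\cap A),\qquad\pi(B\cap A)\cap Z_1=\varnothing,\qquad|B\cap A|<5\ell.
\end{equation}
Put $(\bx,\by)=(\bx(A'),\by(B))$ in case of success, and $(\bx,\by)=(\boldsymbol{0},\boldsymbol{0})$ otherwise.

\medskip
\noindent{\bf Step 4: A second copy.}
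Given $(\bv,Z)$, run an independent copy of the whole experiment, and mark its variables with a tilde. By Lemma~\ref{lem:copies},
\[
\Pr[\ip{\tilde\bx}{\by}\ne0]\ge R^{-10}.
\]
Since $\btau$ is independent of $(\bv,Z)$, the tuples $\btau$ and $\tilde\btau$ are independent and uniform. They agree in at least $t/2$ coordinates with probability at most $2^tQ^{-t/2}=2^tR^{-12}\le R^{-11}$. There are $2^t\le R$ subsets of $[t]$, and $R^{-10}-R^{-11}\ge R^{-11}$. Hence there is a fixed set $J\subseteq[t]$ with $|J|>t/2$ such that the event
\begin{equation}
\label{eq:event}
\ip{\tilde\bx}{\by}\ne0\quad\text{and}\quad\tau_j\ne\tilde\tau_j\ \text{ for all }j\in J
\end{equation}
has probability at least $R^{-12}$.

Suppose that \eqref{eq:event} holds. Then both experiments are successful, and the vertices $\tilde\bh(\tilde A')$ and $\bh(B)$ are adjacent in no coordinate. For $j\in J$, condition (C1) holds, so (C2) must fail. The edges $\tilde e_j$ and $e_j$ share the right endpoint $v_j$. Therefore $\tilde\pi(\tilde A')\cap\pi(B)$ meets the $j$th block. On the other hand, \eqref{eq:row} for the second copy, \eqref{eq:column} for the first, and $Z_1\cap Z_2=\varnothing$ give
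\[
\tilde\pi(\tilde A')\cap\pi(B)\subseteq\tilde T\cap\pi(B\cap A).
\]
Thus, whenever \eqref{eq:event} holds,
\begin{equation}
\label{eq:meet}
\tilde T\cap\pi(B\cap A)\ \text{ meets the $j$th block for every }j\in J.
\end{equation}

\medskip
\noindent{\bf Step 5: Answers from correlated randomness.}
Consider the following two procedures, each of which returns a label for every $j\in J$.
\begin{itemize}
\item Alice is given $(\bc,\omega)$. She draws $\btau$, computes $A$, $W$, and $\B$, and picks $B^\circ\in\B$ uniformly. For each $j\in J$, she picks a uniformly random element of the $j$th block of $B^\circ\cap A$ and returns its coordinate in $[2L]$.
\item Bob is given $(\bv,Z)$. He samples the second copy of the experiment from its conditional distribution. For each $j\in J$, he picks a uniformly random element of the $j$th block of $\tilde T$ and returns its coordinate in $[L]$.
\end{itemize}
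If a required set is empty or undefined, the label $1$ is returned.

Suppose that \eqref{eq:event} holds. Then $B^\circ=B$ with probability at least $R^{-1}$. By \eqref{eq:meet}, for each $j\in J$ there is an element of $B\cap A$ in the $j$th block whose image under $\pi$ lies in $\tilde T$. Since $k\le2^k$ for every block size $k$, the players pick all these elements and their images with probability at least
\[
2^{-|B\cap A|}\,2^{-|\tilde T|}\ge R^{-7}.
\]
Hence their answers satisfy all the edges $e_j$, $j\in J$, with probability at least $R^{-12}R^{-1}R^{-7}=R^{-20}$.

\medskip
\noindent{\bf Step 6: A strategy for the repeated game.}
These procedures are not yet a legal strategy, because the correlation between $\omega$ and $Z$ depends on $\be$. Fix $(\bc,\be)$. Let $F\in[L]^J$ be the tuple obtained by applying the maps $\pi_{e_j}$ to Alice's answers, and let $G\in[L]^J$ be the tuple of Bob's answers. By (P2), Lemma~\ref{lem:decouple} applies. It shows that if $\omega$ and $Z$ are instead drawn independently from their marginal distributions, then the players win with probability at least $\Pr[F=G\mid\bc,\be]^{254}$. By Jensen's inequality, the average of this quantity over $(\bc,\be)$ is at least $R^{-20\cdot254}=R^{-5080}$.

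By (P1), neither marginal distribution depends on $(\bc,\be)$. So Alice can draw $\omega$ privately, and Bob can draw $Z$ privately. They generate the edges with indices outside $J$ from shared randomness. This is a strategy for $\Psi_D^{\otimes|J|}$, and therefore
\[
\val(\Psi_D^{\otimes|J|})\ge R^{-5080}.
\]
However, Lemma~\ref{lem:star} gives $4\,\val(\Psi_D)\le4\sqrt{3/D}\le2^{-44000a}$. By Theorem~\ref{thm:rep} and $|J|>t/2$,
\[
\val(\Psi_D^{\otimes|J|})\le2^{-44000at/8}=R^{-5500}.
\]
This contradiction completes the proof.
\end{proof}

\section{Sampling Bound}
\label{sec:sampling}

We will take $t$ logarithmic in the order of $\HH_\Psi$, so the full power is too large to write down. In this section we show that a small random sample inherits its lower bound. The reason is that a representation of a subset of $\HH^t$ is governed by only $t\,|\V(\HH)|$ subspaces.

\subsection{Covered Sets}

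\begin{definition}
Let $\HH$ be a graph, and let $t,R\ge1$. An \emph{arrangement} consists of a field $\ff$ and subspaces $X_{j,h}\subseteq\ff^R$ for $j\in[t]$ and $h\in\V(\HH)$. Let $N_{j,h}$ be the sum of the subspaces $X_{j,h'}$ over all neighbors $h'$ of $h$. The \emph{covered set} of the arrangement is
\[
\Big\{\bh\in\V(\HH)^t:\ \bigcap_{j=1}^tX_{j,h_j}\not\subseteq\sum_{j=1}^tN_{j,h_j}\Big\}.
\]
\end{definition}

For tuples $\bh^{(1)},\ldots,\bh^{(n)}\in\V(\HH)^t$, not necessarily distinct, the \emph{sampled graph} $\G$ has vertex set $[n]$. Distinct $i$ and $i'$ are adjacent in $\G$ if and only if $\bh^{(i)}$ and $\bh^{(i')}$ are \emph{not} adjacent in $\HH^t$.

\begin{lemma}
\label{lem:covered}
\mbox{}
\begin{enumerate}
\item Every covered set has a representation of dimension $R$ in $\HH^t$, over the field of its arrangement.
\item If the sampled graph satisfies $\mr_\ff(\G)\le R$, then some covered set contains $\bh^{(1)},\ldots,\bh^{(n)}$.
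\end{enumerate}
\end{lemma}

\begin{proof}
1) For each covered tuple $\bh$, choose $\bx_{\bh}$ in $\bigcap_jX_{j,h_j}$ but outside $\sum_jN_{j,h_j}$. Choose $\by_{\bh}$ orthogonal to this sum with $\ip{\bx_{\bh}}{\by_{\bh}}\ne0$. If $h'_j$ is adjacent to $h_j$, then $\bx_{\bh'}\in X_{j,h'_j}\subseteq N_{j,h_j}$, and so $\ip{\bx_{\bh'}}{\by_{\bh}}=0$.

2) Write a fitting matrix as $(\ip{\bx_i}{\by_{i'}})$ with $\bx_i,\by_i\in\ff^R$, and let $X_{j,h}=\spn\{\bx_i:h^{(i)}_j=h\}$. For $\bh=\bh^{(i)}$, the vector $\bx_i$ lies in every $X_{j,h_j}$, and $\by_i$ is orthogonal to every $N_{j,h_j}$. Since $\ip{\bx_i}{\by_i}\ne0$, the tuple $\bh$ is covered.
\end{proof}

To count covered sets over all fields together, we use a version of the zero-pattern bound of R\'onyai, Babai, and Ganapathy~\cite{RBG}. It is essentially due to Nelson~\cite{Nelson}, and a proof is given in the Appendix.

\begin{lemma}
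\label{lem:patterns}
Let $f_1,\ldots,f_M$ be integer polynomials of degree at most $d$ in $k$ variables. Suppose that the absolute values of the coefficients of each $f_i$ sum to at most $\Gamma$, where $\Gamma\ge1$. As $\ff$ ranges over all fields and $z$ over $\ff^k$, the set $\{i:f_i(z)\ne0\}$ takes at most $(Md+1)^k(1+M\log\Gamma)$ values.
\end{lemma}

\begin{lemma}
\label{lem:count}
If $\HH$ has order $m$, then the number of covered sets, over all fields together, is at most
\[
\big(12R^2m^t+1\big)^{4tmR^2}\big(1+12R^2m^t\log(tR)\big).
\]
\end{lemma}

\begin{proof}
Extending the field does not change the covered set, so we may assume that $\ff$ is infinite. Then finitely many nonzero polynomials over $\ff$ can be made nonzero simultaneously. We call such a choice of their variables \emph{generic}.

Choose $R\times R$ matrices $\bP_{j,h}$ with kernel $X_{j,h}$ and $\bN_{j,h}$ with column space $N_{j,h}$. Multiply each $\bP_{j,h}$ on the left, and each $\bN_{j,h}$ on the right, by its own generic $R\times R$ matrix. After this change, for every tuple $\bh$, the matrix $\bP_{\bh}=\sum_j\bP_{j,h_j}$ has kernel $\bigcap_jX_{j,h_j}$, and the matrix $\bN_{\bh}=\sum_j\bN_{j,h_j}$ has column space $\sum_jN_{j,h_j}$. The intersection of these two spaces has dimension $\rk(\bN_{\bh})-\rk(\bP_{\bh}\bN_{\bh})$. Hence $\bh$ is covered if and only if
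\[
R-\rk(\bP_{\bh})>\rk(\bN_{\bh})-\rk(\bP_{\bh}\bN_{\bh}).
\]

Choose two further generic $R\times R$ matrices $\bC$ and $\bC'$. If $\bM$ is any of the $3m^t$ matrices $\bP_{\bh}$, $\bN_{\bh}$, $\bP_{\bh}\bN_{\bh}$, then the $i$th leading principal minor of $\bC\bM\bC'$ is nonzero exactly when $i\le\rk(\bM)$. So the covered set is determined by which of these $3Rm^t$ minors vanish.

The minors are fixed integer polynomials of degree at most $4R$ in the $(2tm+2)R^2\le4tmR^2$ entries of the matrices $\bP_{j,h}$, $\bN_{j,h}$, $\bC$, and $\bC'$. Each entry of $\bC\bM\bC'$ is a sum of at most $t^2R^3$ monomials. Thus the absolute values of the coefficients of a minor sum to at most $R!\,(t^2R^3)^R\le(tR)^{4R}$. The claim follows from Lemma~\ref{lem:patterns}.
\end{proof}

\subsection{The Bound}

\begin{proposition}[Sampling bound]
\label{prop:sampling}
For every integer $a\ge2$ there is a $t_0$ such that the following holds for all $t\ge t_0$. Let $\HH$ be a graph of order at most $2^t$ with a distribution $\mu$ on its vertices, and let $R=2^{at}$ and $n=4^tR^2$. Suppose that no set $S\subseteq\V(\HH^t)$ with $\mu^t(S)\ge1/2$ has a representation of dimension $R$ over any field. Let $\G$ be the sampled graph of $n$ independent tuples drawn from $\mu^t$. Then, with probability at least $1-2^{-n/2}$, we have $\mr_\ff(\G)>R$ for all fields $\ff$.
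\end{proposition}

\begin{proof}
By the first part of Lemma~\ref{lem:covered}, every covered set has measure less than $1/2$. It therefore contains all $n$ tuples with probability at most $2^{-n}$. By Lemma~\ref{lem:count}, the logarithm of the number of covered sets is $O(t^32^tR^2)$, where the implied constant depends only on $a$. This is at most $n/2$ for large $t$. Hence, with probability at least $1-2^{-n/2}$, no covered set contains all the tuples. The second part of Lemma~\ref{lem:covered} completes the proof.
\end{proof}

\section{The Hardness of Approximating the Min-Rank}
\label{sec:hardness}

For a fixed $0<\eps<1/4$, we consider the following promise problem.

\begin{center}
\fbox{\parbox{4.2in}{
{\it Problem}: {\bf $\boldsymbol{\eps}$-GAP MIN-RANK}\\
{\it Input}: A graph $\G$ of order $n$\\
{\it Output}: YES if $\cc(\G)\le n^{\eps}$;\\
\phantom{{\it Output}:} NO if $\mr_\ff(\G)\ge n^{1/2-\eps}$ for every field $\ff$
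}}
\end{center}

\begin{theorem}
\label{thm:main}
For every $0<\eps<1/4$, the $\eps$-gap min-rank problem is NP-hard under randomized reductions. More precisely, there is a randomized polynomial time algorithm that maps each satisfiable formula to a YES instance, and each unsatisfiable formula to a NO instance, with probability at least $0.99$.
\end{theorem}

\begin{proof}
Since $K=3200a^2$, we can choose $a\ge2$ so large that
\[
\frac{\log(4K)}{2a+2}\le\eps.
\]
In particular, $1/(2a+2)\le\eps$. Take $Q$ and $D$ from \eqref{eq:parameters}, and let $\eta=2^{-100a^2}/D$. By Theorem~\ref{thm:2to1}, it suffices to start from a game $\Psi$ with bounded $L$ whose value is at least $1-\eta$ or at most $\eta$.

Build the graph $\HH_\Psi$. Its order $m$ is at most $|E|^DQ\,2^{2LK}$, which is polynomial in the size of $\Psi$. With $t_0$ as in Proposition~\ref{prop:sampling}, let
\[
t=\max\{10,\ t_0,\ \lceil\log m\rceil\},\qquad R=2^{at},\qquad n=4^tR^2=2^{(2a+2)t}.
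\]
Draw $n$ independent tuples from $\mu^t$, and output their sampled graph $\G$. Since $n=O(m^{2a+2})$, this takes polynomial time. The draws can be simulated with fair coins up to a total error of $2^{-10}$.

\medskip
\noindent{\bf The YES case.}
Suppose that $\val(\Psi)\ge1-\eta$. In the coloring of Lemma~\ref{lem:yes}, the exceptional colors have total measure at most
\[
D\eta+2^{-K/32}=2\cdot2^{-100a^2}\le2^{-96a^2}.
\]
Thus a random tuple has at least $t/(24a)$ coordinates of exceptional color with probability at most $2^t2^{-4at}$. The probability that this happens for one of the $n$ tuples is at most $2^{(3-2a)t}\le2^{-10}$.

Suppose that it does not happen. Color each vertex of $\G$ by the sequence of colors of the coordinates of its tuple. Two tuples with the same sequence are adjacent in no coordinate, so every color class is a clique of $\G$. Counting the possible sequences, we obtain
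\[
\cc(\G)\le2^tK^tQ^{t/(24a)}=(4K)^t\le n^{\eps}.
\]

\medskip
\noindent{\bf The NO case.}
Suppose that $\val(\Psi)\le\eta\le1/D$. By Theorem~\ref{thm:power} and Proposition~\ref{prop:sampling}, with probability at least $1-2^{-n/2}$, every field $\ff$ satisfies
\[
\mr_\ff(\G)>R=n^{1/2-1/(2a+2)}\ge n^{1/2-\eps}.\qedhere
\]
\end{proof}

The \emph{orthogonality dimension} of a graph over $\ff$ is the least dimension of a representation of its vertex set in which $\bx_h=\by_h$ for all $h$. The \emph{completion rank} of a partially specified matrix is the least rank obtainable by filling in its missing entries.

\begin{corollary}
\label{cor:approx}
Let $0<\eps<1/2$, and let $\ff$ be any field. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized polynomial time algorithm approximates any of the following within a factor of $n^{1/2-\eps}$:
\begin{enumerate}
\item the min-rank over $\ff$ of a graph, or of a digraph, of order $n$;
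\item the length of a shortest scalar linear index code for $n$ receivers, when the finite field may be chosen freely;
\item the orthogonality dimension over $\ff$ of a graph of order $n$;
\item the completion rank over $\ff$ of an $n\times n$ matrix whose specified entries are zeros and ones.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\eps/3$. It suffices to check that each quantity lies between $\min_{\ff'}\mr_{\ff'}(\G)$ and $\cc(\G)$, for an input easily computed from $\G$. For 1) and 2), this is Theorem~\ref{thm:known}. For 3), take the graph $\overline{\G}$. The lower bound holds by definition, and the upper bound follows by assigning the $i$th unit vector to the $i$th clique of a cover. For 4), specify ones on the diagonal and zeros at the distinct nonadjacent pairs of $\G$. By scaling the rows of a fitting matrix, we see that the completion rank equals $\mr_\ff(\G)$.
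\end{proof}

\begin{remark}
The gap extends to vector linear codes of moderate block length. A vector linear code with block length $b$ yields a scalar linear code of the same length, by setting all but the first symbol of every message to zero. Hence, on a NO instance, every such code has transmission rate at least $n^{1/2-\eps}/b$.
\end{remark}

\section{Conclusion and Open Problems}
\label{sec:conclusion}

We have shown that, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the length of an optimal scalar linear index code cannot be efficiently approximated within $n^{1/2-\eps}$, whatever the field. Three questions remain open.

\medskip
\noindent{\bf Open Problem I:} Decide whether the min-rank is hard to approximate within $n^{1-\eps}$, as asked in~\cite{CH}. We were unable to do so. Our only loss is in Proposition~\ref{prop:sampling}, where an arrangement has about $R^2$ degrees of freedom. A version of that proposition with $n=C^tR$, for an absolute constant $C$, would give the exponent $1-\eps$. For random graphs, a similar square root loss was removed by Golovnev, Regev, and Weinstein~\cite{GRW}, but their argument uses the independence of the edges.

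\medskip
\noindent{\bf Open Problem II:} Obtain a polynomial gap by a deterministic polynomial time reduction.

\medskip
\noindent{\bf Open Problem III:} Obtain a polynomial gap for vector linear codes of unbounded block length, or for the broadcast rate of nonlinear codes. The complexity of the latter was asked about in~\cite{DSC}.

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:patterns}]
List the sets that occur as $I_1,\ldots,I_N$, in order of nonincreasing size. Let $z_j$ be a point, over some field, that realizes $I_j$, and put $g_j=\prod_{i\in I_j}f_i$. Then $g_j(z_j)\ne0$. For $j'<j$ we have $I_{j'}\not\subseteq I_j$, and so $g_{j'}(z_j)=0$. Hence $g_j$ is not an integer linear combination of $g_1,\ldots,g_{j-1}$.

Each $g_j$ has degree at most $Md$. We may therefore identify it with its coefficient vector in $\mathbb{Z}^{\Delta}$, where $\Delta=(Md+1)^k$. This vector has Euclidean norm at most $\Gamma^M$. Let $\Lambda_j$ be the lattice generated by $g_1,\ldots,g_j$. We have shown that
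\[
\{0\}=\Lambda_0\subsetneq\Lambda_1\subsetneq\cdots\subsetneq\Lambda_N.
\]
Let $w_j$ be the covolume of $\Lambda_j$ in its real span, with $w_0=1$. Since $w_j^2$ is the Gram determinant of linearly independent integer vectors, $w_j\ge1$.

At most $\Delta$ steps of the chain increase the rank, and each of them multiplies the covolume by at most $\Gamma^M$. At every other step, $\Lambda_{j-1}$ has index at least two in $\Lambda_j$, so $w_j\le w_{j-1}/2$. Since $w_N\ge1$, there are at most $\Delta M\log\Gamma$ steps of the second kind. Thus $N\le\Delta(1+M\log\Gamma)$.
\end{proof}

\end{document}
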